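\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{opm}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Gra}{\mathsf{Gra}}
\newcommand{\PaB}{\mathsf{PaB}}
\newcommand{\Etwo}{\mathsf E_2}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\qc}{\mathrm{qc}}
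\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\len}{length}

\title{Prestacks and the Derived Invariance of Liftability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F08, 14D15, 14G17, 18F20, 18M70, 53D55}
\keywords{prestacks, Witt vectors, derived categories, formality, crystalline cohomology}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a perfect field $k$ whose characteristic exceeds an absolute constant. We prove that $X$ lifts formally to the Witt vectors of $k$ as soon as its structure sheaf lifts to a prestack of possibly noncommutative algebras. It follows that liftability is a derived invariant, and that it passes from $Y$ to $X$ whenever $D^b(X)$ embeds in $D^b(Y)$. Nothing is assumed about the dimension, the canonical bundle or the torsion in the cohomology of $X$. We dequantize the prestack by a $p$-adically convergent formality morphism, and then remove its twists using the Hodge-to-de Rham degeneration of Fontaine and Messing.
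\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{parintro}

In 1961, Serre found a smooth projective variety in characteristic $p$ that cannot be lifted to characteristic zero \cite{serre61}, and we now know that the first obstruction to lifting can occur at any order \cite{vakil}. A variety $X$, however, has deformations that are not schemes. Its structure sheaf can be deformed as a \emph{prestack}: the algebras of functions may become noncommutative, and the restriction maps need only compose up to inner automorphisms. To first order, this enlarges $H^1(X,T_X)$ to
\begin{equation}\label{eqhkr}
H^0(X,\Lambda^2T_X)\oplus H^1(X,T_X)\oplus H^2(X,\cO_X).
\end{equation}
These are the deformations seen by the derived category, and a derived equivalence mixes the three summands \cite{toda}. A lift of one variety therefore produces only a noncommutative lift of its Fourier--Mukai partners.

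We ask whether the two additional directions can make a non-liftable variety liftable. Our main result is that over the Witt vectors, and for large $p$, they cannot.

\begin{theorem}[Theorem \ref{thmmain}]
There is an absolute constant $p_0$ with the following property. Let $k$ be a perfect field of characteristic $p\geq p_0$, let $W$ be its ring of Witt vectors, and let $X$ be a smooth projective variety over $k$. The following are equivalent.
\begin{enumerate}
\item $X$ lifts to a smooth formal scheme over $W$.
\item $\cO_X$ lifts to a prestack of $p$-adically complete flat $W$-algebras.
\item There are a $p$-adically complete flat dg $W$-algebra $B$ and a $k$-linear fully faithful exact functor $D_\qc(X)\longrightarrow D(B/p)$.
\end{enumerate}
\end{theorem}

\begin{cor}[Corollary \ref{corderived}]
Let $X$ and $Y$ be smooth projective varieties over such a field, and suppose that $D^b(X)$ embeds fully faithfully in $D^b(Y)$. If $Y$ lifts formally to $W$, then so does $X$. In particular, formal liftability to $W$ is a derived invariant.
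\end{cor}

The constant $p_0$ depends neither on $X$ nor on its dimension. It is effective, but we have not tried to optimize it, and small primes remain open.

\subsection{Deformations of prestacks}

Deformations of a prestack are controlled by its Gerstenhaber--Schack complex \cite{gs,dvl}, and for a structure sheaf they describe the deformations of its category of modules \cite{lowen}. Campos and Hermans proved the Deligne conjecture in this setting: in characteristic zero, the complex is an algebra over an explicit $\Etwo$-operad \cite{ch}. Since Tamarkin's work \cite{tamarkin98}, the main purpose of such $\Etwo$-structures has been formality, which translates noncommutative deformations into Poisson geometry. For smooth varieties in characteristic zero, this translation is due to Kontsevich and Yekutieli \cite{kontsevich01,yekutieli}; see also \cite{bgnt}. Kontsevich asked whether the quantization of quadratic brackets converges $p$-adically \cite[Questions 1]{kontsevich01}, and Boavida de Brito and Horel proposed a version of formality in positive characteristic \cite{bh}. We use the translation in mixed characteristic, where no commutative lift is available as a base point.

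Some cases of our results are known in every characteristic. If $H^0(X,\Lambda^2T_X)=0$, every prestack lift is commutative, because its first nonzero commutator would be a global bivector field. Liftability descends along morphisms with $Rf_*\cO_Y=\cO_X$ \cite{cvs}, and from a blow-up to its smooth centre \cite{ls}. Fourier--Mukai transforms between K3 surfaces and between Calabi--Yau varieties are deformed in mixed characteristic in \cite{lo,rienks}. On the other hand, even the Hodge numbers are not derived invariants in positive characteristic \cite{ab}. To our knowledge, the general case was open.

\subsection{Structure of the proof}

Modulo $p^2$ the lifting problem is linear, and one can average a prestack with its opposite. At higher orders, the obstruction in $H^2(X,T_X)$ receives nonlinear contributions from the outer summands of \eqref{eqhkr}, and we have to remove them to all orders.

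In \S\ref{parformality} we prepare a formality morphism whose coefficients have small $p$-adic denominators. Our model of $\Etwo$ is not the one of \cite{ch}. We use the chains on parenthesized braids, as in \cite{tamarkin03}, because they carry a Galois action.

In \S\ref{parcurved} we expand a prestack lift on small $p$-adic discs around the points of $X$. This is a crystalline version of the Fedosov resolution \cite{dolgushev05}, and it does not require a lift of $X$. In \S\ref{pardequant} we apply formality to each disc. The outcome is a bundle of Poisson algebras with a connection $\nabla$ whose curvature is Hamiltonian:
\[
\nabla^2=\{F,-\}.
\]
If $\nabla$ were flat, its horizontal sections would be a commutative lift of $X$.

In \S\ref{paruntwist} we make $\nabla$ flat. The form $F$ can be made central provided that certain classes in $H^2(X,\cO_X)$ come from crystalline cohomology. In the presence of torsion, not every class does. The key point is a bootstrap. Once $F$ is central modulo $p^n$, we obtain a commutative lift modulo $p^{n+1}$. The Hodge theory of that lift then shows that the classes we need do come from crystalline cohomology.

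Finally, in \S\ref{parderived}, we construct prestack lifts from fully faithful functors.

\medskip
\noindent\emph{Conventions.}
We fix $k$, $W$ and $X$ as above, with $X$ connected of dimension $r\geq1$, and put $W_n=W/p^n$ and $W_\infty=W$. A \emph{lift} of a $k$-algebra is a $p$-adically complete torsion-free $W$-algebra together with an identification of its reduction. Completeness of graded objects is understood degreewise.

Norms are written additively as real valuations $v$, with $v(p)=1$. For a multilinear map $T$, we let $v(T)$ be the infimum of $v(T(f_1,\dots,f_m))-\sum v(f_i)$, and we call $T$ \emph{bounded} if $v(T)>-\infty$. We put
\[
\eta=\frac1{p-1},\qquad\text{so that}\qquad v(n!)\leq\eta n .
\]
The symbol $O(\eta)$ denotes a quantity bounded by an absolute multiple of $\eta$. Finitely many such multiples occur, and we choose $p_0$ so that all of them, as well as $4\eta$, are smaller than $1/100$.

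\section{A formality morphism with $p$-adic bounds}\label{parformality}

\subsection{Graphs and braids}

\subsubsection{The operad $\Gra$}

We recall Kontsevich's graphs \cite{kontsevich03} in the operadic form of \cite{dolgushev21}. There are two colours, \emph{aerial} and \emph{terrestrial}. Let $\Gra(n)$ be the exterior algebra over $\Q_p$ on generators $e_{ij}$, where $i\neq j$ run over $n$ aerial vertices. The algebra $\Gra(n,m)$ has $m$ further, linearly ordered, terrestrial vertices, and a generator $e_{ij}$ for each aerial $i$ and each $j\neq i$. A monomial is a directed graph, and its homological degree is its number of edges.

One can insert $\Gamma'\in\Gra(n')$ at an aerial vertex $x$ of $\Gamma$, and $\Gamma'\in\Gra(n',m')$ at a terrestrial one. To form $\Gamma\circ_x\Gamma'$, replace $e_{ix}$ and $e_{xj}$ in $\Gamma$ by $\sum_ae_{ia}$ and $\sum_ae_{aj}$, where $a$ runs over the vertices of $\Gamma'$, and multiply by $\Gamma'$.

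This operad acts on the pair formed by the polyvector fields $\Q_p[y_1,\dots,y_r,\xi_1,\dots,\xi_r]$ and the functions $\Q_p[y_1,\dots,y_r]$. The edge $e_{ij}$ applies $\partial/\partial\xi_a$ to the $i$-th input and $\partial/\partial y_a$ to the $j$-th input, summed over $a$. The inputs are then multiplied, and for $\Gra(n,m)$ one sets $\xi=0$. These operations are $\GL_r$-equivariant and have integer coefficients.

An \emph{open-closed structure} in a two-coloured dg operad is a morphism from the quasi-free operad of open-closed homotopy algebras \cite{ks,dolgushev21}. It consists of $\mathbb S_n$-invariant elements $l_n$ of degree $2n-3$, for $n\geq2$, and $u_{n,m}$ of degree $2n+m-2\geq0$. Their boundaries are the signed sums of composites $l\circ l$, respectively $u\circ l$ and $u\circ u$, indexed by the codimension one strata of Kontsevich's configuration spaces. Suppose that the operad is $\Gra$, that $u_{0,2}$ is the product, and that $u_{0,m}=0$ for $m>2$. Then $l$ is an $\mathsf L_\infty$-structure on polyvector fields, and $u$ is an $\mathsf L_\infty$-morphism from it to the Hochschild complex.

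\begin{prop}\label{propformality}
There is an $\mathsf L_\infty$-morphism $\Psi$ from polyvector fields with the Schouten bracket to the Hochschild complex, with components in $\Gra$, such that:
\begin{enumerate}
\item $\Psi_1$ is the Hochschild--Kostant--Rosenberg (HKR) map, and $\Psi_2$ vanishes on pairs of vector fields;
\item the coefficient of each graph with $e$ edges has valuation at least $-2\eta e$.
\end{enumerate}
\end{prop}

Formality is deduced from a Galois-type symmetry in \cite{petersen,bh}. The recursion and the estimate at the end of our proof are those used for associators by Alekseev, Podkopaeva and \v Severa \cite{aps}.

\subsubsection{The operad $\PaB$}

Let $\PaB(n)$ be the groupoid of parenthesized braids. Its objects are the parenthesized orderings of $\{1,\dots,n\}$, its morphisms are the braids joining equal labels, and operadic composition is cabling. We add a second colour, by a variant of Idrissi's model of the Swiss-cheese operad \cite{idrissi}.

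An object of $\PaB(n,m)$ is an ordering of $n$ aerial and $m$ terrestrial labels, the latter in their given order, together with a partition of the aerial labels into intervals called \emph{clusters}. A morphism is a braid in which the terrestrial strands stay behind the aerial ones and do not cross each other. It is determined by its endpoints and its aerial part. Composition is again cabling. Labels inserted at an aerial $x$ lose their parentheses and join the cluster of $x$, while labels inserted at a terrestrial $x$ keep their own clusters.

For a braid $b$, let $o_{ij}(b)$ be the signed number of crossings in which strand $i$ passes in front of strand $j$. A crossing is positive if the front strand starts on the left. For an object of $\PaB(n,m)$, put $s_{ij}=\frac12$ if $i$ precedes $j$ within one cluster, and $s_{ij}=0$ otherwise. Define
\[
w_{ij}(b)=\begin{cases}\frac12\big(o_{ij}(b)+o_{ji}(b)\big)&\text{in }\PaB(n),\\
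o_{ij}(b)+s_{ij}(\text{target})-s_{ij}(\text{source})&\text{in }\PaB(n,m).\end{cases}
\]
This vanishes for terrestrial $i$, so $w(b)=\sum w_{ij}(b)e_{ij}$ lies in $\Gra$. Let $C(\PaB)$ be the dg operad of normalized integral chains on the nerves.

\begin{lemma}\label{lemvol}
The formula $\vol[b_1|\dots|b_e]=w(b_1)\cdots w(b_e)/e!$ defines a morphism of dg operads $C(\PaB)\longrightarrow\Gra$.
\end{lemma}

\begin{proof}
The function $w$ is additive under composition of braids, so $\vol$ kills degenerate simplices and boundaries. Next, $o_{ij}-o_{ji}$ is the indicator of ``$i$ precedes $j$'' at the source minus the same indicator at the target. Hence the two formulas for $w_{ij}$ agree when $i$ and $j$ share a cluster at both ends. It follows from the definition of cabling that
\[
w(b\circ_xb')=w(b)\circ_x1+1\circ_xw(b'),
\]
where $1$ denotes a graph without edges. The composite of simplices of dimensions $e$ and $e'$ is a signed sum of $\binom{e+e'}{e}$ shuffles. They all have the same image under $\vol$, and these images add up to the composite of the two volumes.
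\end{proof}

\subsection{The morphism $\Psi$}

\subsubsection{Fundamental chains}

\begin{lemma}\label{lemchains}
The operad $C(\PaB)$ has an open-closed structure $(L,U)$ in which $U_{0,2}$ and $U_{1,0}$ are the unique objects, $U_{0,m}=0$ for $m>2$, and $L_2$ is, up to sign, the sum of the two positive crossings in $\PaB(2)$.
\end{lemma}

\begin{proof}
We argue by induction on the degree. At each step, the prescribed boundary is an invariant cycle, and we need an invariant chain bounding it. For $n=0$ the only condition is associativity. For $n\geq1$, the group $\mathbb S_n$ acts freely on objects, so the invariant chains compute the homology of the braid group $\Br_n$. We have $H_i(\Br_n,\Z)=0$ for $i\geq n$, and $H_2(\Br_3,\Z)=0$ \cite{arnold}.

The obstruction for $L_n$ has degree $2n-4$, so it vanishes for $n\geq3$. The obstruction for $U_{n,m}$ has degree $2n+m-3$, so it vanishes for $n+m\geq3$. For $U_{1,1}$ we take, with the appropriate sign, the crossing that joins the two objects. The prescribed boundary of $U_{2,0}$ is a signed sum of $U_{1,0}\circ L_2$ and of the symmetrization of $U_{1,1}\circ U_{1,0}$. Each of these has total crossing number $\pm2$. The crossing number detects $H_1(\Br_2,\Z)$, so the last obstruction vanishes for one choice of the sign of $L_2$.
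\end{proof}

Put $(l,u)=\vol(L,U)$. A graph with $e$ edges has a coefficient of valuation at least $-\eta e$ in $l$ and $u$. Replacing $w$ by $-w$ if necessary, we may assume that $l_2=\pm(e_{12}+e_{21})$ is the Schouten bracket. In each arity, $u_1$ is a multiple of the HKR map. It is the identity on functions and preserves brackets in cohomology, so it equals the HKR map. It remains to remove the higher brackets $l_n$, which are of the kind found by Shoikhet \cite{shoikhet}.

\subsubsection{The Galois symmetry}

An \emph{isotopy} is a sequence $g$ of $\mathbb S_n$-invariant aerial operations $g_n$ of degree $2n-2$ with $g_1=1$, regarded as an $\mathsf L_\infty$-morphism. The isotopies in $\Gra$ form a group, which acts linearly on $\mathsf L_\infty$-structures. Fix a topological generator $\lambda$ of $\Z_p^\times$, and let $\rho$ be the operad automorphism that multiplies arity $n$ by $\lambda^{n-1}$.

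\begin{lemma}\label{lemgalois}
There is an isotopy $h$ in $\Gra$ with $h\cdot l=\lambda^{-1}\rho(l)$, in which graphs with $e$ edges have coefficients of valuation at least $-\eta e$.
\end{lemma}

\begin{proof}
The absolute Galois group of $\Q$ acts on the profinite completion of the aerial operad $\PaB$, fixing its objects \cite{drinfeld,ihara,horel}. An element raises the crossing to the power given by the cyclotomic character, and multiplies the associator by an element of the closed commutator subgroup of the pure braid group. Choose an element $\sigma$ with $p$-adic cyclotomic character $\lambda$. The $w_{ij}$ extend continuously with values in $\Z_p$. We have $w\sigma=\lambda w$, since this holds on the crossing and the associator, which generate the operad.

Let $\widehat C$ be the operad of completed $\Z_p$-chains on the profinite nerves. The morphism $\vol$ extends to $\widehat C$, and $\vol(\sigma L_n)=\lambda^{2n-3}l_n$. Braid groups are good in the sense of Serre \cite[I.2.6]{serregc}, so the invariants of $\widehat C(n)$ compute $H_*(\Br_n,\Z_p)$.

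We construct an isotopy $H$ from $\rho(L)$ to $\sigma L$ in $\widehat C$ by induction on the arity. The obstruction to $H_n$ lies in $H_{2n-3}(\Br_n,\Z_p)$, which is zero for $n\geq3$. For $n=2$ it is the class of $\sigma L_2-\lambda L_2$, whose crossing number is zero. Now take $h=\rho^{-1}(\vol H)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propformality}]
There is a unique isotopy $g$ with $g=\rho(g)\circ h$, because in arity $n\geq2$ this equation reads
\[
(1-\lambda^{n-1})g_n=\sum_{j<n}\lambda^{j-1}\,g_j(h,\dots,h)_n .
\]
The valuation of $1-\lambda^i$ is $1+v(i)$ if $p-1$ divides $i$, and is zero otherwise. Hence $\prod_{0<i<n}(1-\lambda^i)$ has valuation at most $2\eta(n-1)$. Since $g_n$ has $2n-2$ edges, $g$ satisfies the bound (2). This bound is preserved by composition and inversion.

The structure $l'=g\cdot l$ satisfies $l'=\rho(g)\cdot\lambda^{-1}\rho(l)=\lambda^{-1}\rho(l')$, that is, $l'_n=\lambda^{n-2}l'_n$. So $l'=l_2$, and we take $\Psi=u\circ g^{-1}$. On two vector fields, $\Psi_2$ is a multiple of $e_{12}e_{21}$. This graph is anti-invariant under $\mathbb S_2$, so the multiple is zero.
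\end{proof}

\section{The curved algebra of a prestack}\label{parcurved}

\subsection{Prestack lifts}

We use prestacks as in \cite{dvl,ch}, with values in categories with one object.

\begin{mydef}\label{defprestack}
A \emph{prestack lift} of $X$ consists of the following data, for affine opens $V\supseteq V'\supseteq V''$ of $X$:
\begin{itemize}
\item a lift $\A(V)$ of $\cO_X(V)$, not necessarily commutative;
\item a homomorphism $f_{VV'}:\A(V)\longrightarrow\A(V')$ lifting the restriction;
\item a \emph{twist} $c_{VV'V''}\in1+p\A(V'')$, which conjugates $f_{V'V''}f_{VV'}$ into $f_{VV''}$.
\end{itemize}
Restrictions and twists are trivial when two of the opens coincide, and for $U\supseteq V$ we require $c_{UVV''}\,c_{VV'V''}=c_{UV'V''}\,f_{V'V''}(c_{UVV'})$.
\end{mydef}

Until the end of \S\ref{paruntwist}, we fix a prestack lift $\A$ of $X$.

\subsubsection{Charts}

Some twist of $T_X$ is globally generated. Hence we can embed $X$ in a product $Z$ of a projective space and a Grassmannian over $W$, in such a way that $T_X$ is the restriction of a vector bundle $E$ on $Z$. Cover $X$ by finitely many affine opens $Z_\alpha$ of the $p$-adic completion of $Z$, each equipped with
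\begin{itemize}
\item \'etale coordinates $x=(x_1,\dots,x_r)$ and $z$, such that $U_\alpha=X\cap Z_\alpha$ is defined by the ideal $(p,z)$;
\item a basis $y_1,\dots,y_r$ of $E^\vee$ that restricts to $dx_1,\dots,dx_r$ on $U_\alpha$.
\end{itemize}
We add a superscript $\alpha$ when needed, and write $U_I=\bigcap_{\alpha\in I}U_\alpha$. The equation $z=0$ defines a commutative lift of $U_\alpha$, whose structure sheaf we denote by $A_\alpha$. The coordinates identify the completion $\widehat\cO$ of $\cO_Z$ along $X$ with $A_\alpha[\![z]\!]$ on $U_\alpha$. Commutative products will be denoted by $\mu$.

\subsubsection{Tame operators}

Write $\partial^{[\nu]}=\partial^\nu/\nu!$ for the divided derivatives in $x$. A multilinear operator on sections of $A_\alpha$ is \emph{tame} if it has the form
\[
\sum a_{\nu_1\dots\nu_m}\,\partial^{[\nu_1]}\otimes\dots\otimes\partial^{[\nu_m]}\qquad\text{with}\qquad 2v(a_{\nu_1\dots\nu_m})\geq|\nu_1|+\dots+|\nu_m|.
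\]
Equivalently, for each $n$ it is polydifferential of total order at most $2n$ modulo $p^{n+1}$. So tameness is independent of the coordinates. Tame operators are closed under composition, restrict to smaller opens, and are determined by their values on polynomials in $x$.

\begin{lemma}\label{lemtame}
Let $V'\subseteq V\subseteq U_\alpha$ be affine opens.
\begin{enumerate}
\item Every lift of $\cO_X(V)$ is isomorphic to $A_\alpha(V)$ with a tame product.
\item For any tame lifted products on $A_\alpha(V)$ and $A_\alpha(V')$, every homomorphism $A_\alpha(V)\longrightarrow A_\alpha(V')$ that lifts the restriction is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Hochschild complex of $\cO_X(V)$ with values in $\cO_X(V')$, with differential $\delta$. Its polydifferential subcomplex is graded by the total order and computes $\cO_X(V')\otimes\Ext_{k[y]}(k,k)$. By the HKR theorem, which holds for smooth algebras in every characteristic, the inclusion of this subcomplex is a quasi-isomorphism. Moreover, the classes of degree $m$ have total order $m$. Therefore, for $n\geq1$, a cochain $C$ of arity at most $2$ for which $\delta C$ has total order at most $2n$ is the sum of a coboundary and an operator of total order at most $2n$. In arity $1$ there are no coboundaries.

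For (1), identify the lift with $A_\alpha(V)$ as a $W$-module. Suppose that its product is $\star_n+p^nC$ with $\star_n$ tame, as it is for $n=1$ and $\star_1=\mu$. Modulo $p^{n+1}$, the associator of $\star_n$ is $\pm p^n\delta C$ and has total order at most $2n$. So the first paragraph applies to $C$ modulo $p$. We remove the coboundary by conjugating with an operator congruent to $1$ modulo $p^n$, and this yields $\star_{n+1}$. The process converges. For (2), the same induction applies to the equation expressing multiplicativity, and no conjugation is needed.
\end{proof}

\subsubsection{The matrix form of a prestack}

For affine $V\subseteq U_{\alpha\beta}$, put $M_{\alpha\beta}(V)=\A(V)$, with restrictions
\[
a\longmapsto c_{U_\alpha VV'}\,f_{VV'}(a)\,c_{U_\beta VV'}^{-1}.
\]
By the coherence of the twists, these are presheaves. The product of $\A$ gives associative pairings $M_{\alpha\beta}\times M_{\beta\gamma}\longrightarrow M_{\alpha\gamma}$.

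By Lemma \ref{lemtame}, we can write $M_{\alpha\alpha}(U_\alpha)=(A_\alpha(U_\alpha),\star_\alpha)$ with $\star_\alpha$ tame. For $V\subseteq U_\alpha$, the lemma provides an isomorphism $M_{\alpha\alpha}(V)\cong(A_\alpha(V),\star_\alpha)$ compatible with the restriction from $U_\alpha$. These isomorphisms are compatible with all restrictions, since tame operators are determined on polynomials.

Choose $g_{\alpha\beta}\in M_{\alpha\beta}(U_{\alpha\beta})$ lifting $1$, and identify $A_\alpha$ with $M_{\alpha\beta}$ by $a\mapsto ag_{\alpha\beta}$. The pairings become
\begin{equation}\label{eqpairing}
A_\alpha\times A_\beta\longrightarrow A_\alpha,\qquad(a,b)\longmapsto a\star_\alpha G_{\alpha\beta}(b)\star_\alpha c_{\alpha\beta\gamma},
\end{equation}
where $g_{\alpha\beta}b=G_{\alpha\beta}(b)g_{\alpha\beta}$ and $g_{\alpha\beta}g_{\beta\gamma}=c_{\alpha\beta\gamma}g_{\alpha\gamma}$. Here $c_{\alpha\beta\gamma}\equiv1$ modulo $p$. Choose an isomorphism $\psi:A_\beta\longrightarrow A_\alpha$ of commutative lifts over $U_{\alpha\beta}$. By Lemma \ref{lemtame}, $G_{\alpha\beta}\psi^{-1}$ is tame and congruent to $1$ modulo $p$.

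\subsection{The algebra of jets}

\subsubsection{The algebras $\Omega$ and $\cJ$}

Consider the $\GL_r$-invariant differential forms on the frame bundle of $E$, with coefficients in $\widehat\cO[1/p]$. On $U_\alpha$ they form the exterior algebra over $A_\alpha[\![z]\!][1/p]$ on $dx$, $dz$ and $r^2$ further one-forms $\theta_{ab}$. The pullback of $E$ to its frame bundle is trivial, and its flat connection is $dy_a=\sum_b\theta_{ab}y_b$. The $\theta_{ab}$ generate the Chevalley--Eilenberg complex of $\gl_r$. Under a change of chart, $\theta$ is conjugated and shifted by a matrix of forms on $Z$.

For a nonempty set $I$ of charts, we adjoin the polynomial forms on the simplex with coordinates $t_\alpha$, $\alpha\in I$, where $\sum t_\alpha=1$. Choose a chart in $I$, eliminate one of the $t_\alpha$, and put
\begin{gather*}
v(z^\nu)=v(\nu!)+\tfrac23|\nu|,\qquad v(t^\nu)=v(\nu!)-\eta|\nu|,\qquad v(y^\nu)=\tfrac13|\nu|,\\
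v(dz)=\tfrac23,\qquad v(dt)=-\eta,\qquad v(dx)=\tfrac13,\qquad v(\theta)=0.
\end{gather*}
The valuation of a term is the sum of these numbers and of the $p$-adic valuation of its coefficient in $A_\alpha[1/p]$. The valuation of a sum is the minimum over its terms. Then $v(\mu)\geq0$ and $v(d)\geq0$.

This valuation does not depend on the choices. Indeed, for a real number $s$, the functions $f$ with $v(f^j)\geq v(j!)+sj$ for all $j$ are closed under addition and under multiplication by functions of nonnegative valuation. For $s=\frac23$ they include the ideal $(p,z)$, which contains the coordinates $z^\beta$ of any other chart. For $s=-\eta$ they include $1$, and hence the eliminated variable. The required bounds on $dx^\beta$, $dz^\beta$, $\theta^\beta$ and $y^\beta$ are immediate. Note also that the forms on $Z$ of positive degree have valuation at least $\frac13$.

For affine $V\subseteq U_I$, let $\Omega_I(V)$ be the completion of this dg algebra of forms, and let $\cJ_I(V)$ be the completion of $\Omega_I(V)[y]$. If $V$ is affine or $V=X$, let $\Omega(V)$ consist of the families $(f_I\in\Omega_I(V\cap U_I))_I$ that are compatible with restriction to faces, with $v(f)=\min v(f_I)$. We define $\cJ(V)$ in the same way. This is the Thom--Sullivan construction, with divided powers in the manner of Cartan \cite{cartan}. If $f$ is a section over $V\cap U_\alpha$, then $t_\alpha f$ extends by zero to $V$. So the $t_\alpha$ form a partition of unity, and each use of it costs $\eta$ in valuation.

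\subsubsection{The Lie algebras $\g$ and $\h$}

Let $\g$ be the dg Lie algebra of global polyvector fields in the variables $y$ with coefficients in $\cJ$, where $v(\partial/\partial y_a)=-\frac13$. Let $\h$ be the dg Lie algebra of compatible families of bounded $\Omega_I$-multilinear operators on the $\cJ_I(U_I)$. Such an operator is given by its values on monomials in $y$, so it restricts to faces and to smaller opens. The differentials are $d$ on $\g$ and $d+\delta$ on $\h$, where $\delta=[\mu,-]$. An element of arity $m$ and form degree $j$ has degree $m+j-1$. We write $R(S)$ for the Maurer--Cartan expression of an element $S$ of degree $1$ in either algebra.

On $U_\alpha$, let $\nabla_\alpha$ be the derivation of $\cJ$ that extends $d$ on $\Omega$ and sends $y_a$ to $-dx_a$. It squares to zero. We have $\nabla_\alpha=d+\omega_\alpha$ with
\[
\omega_\alpha=-\sum_a\Big(dx_a+\sum_b\theta_{ab}y_b\Big)\frac{\partial}{\partial y_a}.
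\]
Write $y^\beta=Jy^\alpha$. Modulo $(p,z)$, the matrix $J$ is the Jacobian of $x^\beta$ with respect to $x^\alpha$. Hence
\[
(\nabla_\beta-\nabla_\alpha)y^\beta=J\,dx^\alpha-dx^\beta-(dJ)y^\alpha
\]
has valuation at least $\frac23$, so that $v(\omega_\beta-\omega_\alpha)\geq\frac13$. The element $\omega=\sum t_\alpha\omega_\alpha\in\g^1$ therefore satisfies
\begin{equation}\label{eqomega}
v(\omega)\geq0,\qquad v(\omega-\omega_\alpha)\geq\tfrac13-\eta\ \text{ on }U_\alpha,\qquad v(R(\omega))\geq\tfrac13-\eta.
\end{equation}
We also regard $\omega$ as an element of $\h^1$.

\subsection{The Maurer--Cartan element of a prestack}

\begin{lemma}\label{lemtaylor}
There are $\Omega$-bilinear pairings $m_{\alpha\beta\gamma}$ on $\cJ$ over $U_{\alpha\beta\gamma}$, independent of $t$, with $v(m_{\alpha\beta\gamma}-\mu)\geq\frac13$. They make the $I\times I$ matrices over $\cJ_I$ into a dg algebra $\cM_I$, whose differential is $\nabla_\alpha$ on the row $\alpha$.
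\end{lemma}

\begin{proof}
The Taylor map $\tau_\alpha(a)=\sum\partial^{[\nu]}(a)y^\nu$ is a ring homomorphism from $A_\alpha$ to the kernel of $\nabla_\alpha$, of valuation $0$. Since $\tau_\alpha(x_a)=x_a+y_a$, the $\Omega$-span of its image is dense. An \emph{expansion} of a multilinear map between the sheaves $A_\alpha$ is a bounded $\Omega$-multilinear operator on $\cJ$ that is intertwined with it by the Taylor maps. By density, expansions are unique and compatible with composition. They also intertwine the $\nabla_\alpha$, because the defect is an expansion of zero. It therefore suffices to expand the factors of \eqref{eqpairing}.

A tame operator is expanded by applying $\tau_\alpha$ to its coefficients and differentiating in $y$. A term whose coefficient has valuation $n\geq1$ has total order at most $2n$, so its expansion has valuation at least $n-\frac23n\geq\frac13$. This takes care of $\star_\alpha-\mu$ and $G_{\alpha\beta}\psi^{-1}-1$. Further, $v(\tau_\alpha(c_{\alpha\beta\gamma})-1)\geq1$.

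For $\psi$, consider the $\Omega$-algebra map that sends $y^\beta$ to $\tau_\alpha\psi(x^\beta)-x^\beta$. The constant term of this series lies in $(p,z)$, and its linear term is $y^\beta$ modulo $(p,z)$. So it differs from $y^\beta$ by terms of valuation at least $\frac23$, and the map differs from the identity by an operator of valuation at least $\frac13$. Its composite with $\tau_\beta$ agrees with $\tau_\alpha\psi$ on the coordinates $x^\beta$, and everywhere modulo elements of valuation at least $\frac13$. Since the coordinates are \'etale, the two homomorphisms are equal.
\end{proof}

\begin{prop}\label{propcurved}
There is $T\in\h^1$ with $R(T)=0$ and $v(T-\omega)\geq\frac13-O(\eta)$.
\end{prop}

\begin{proof}
A Maurer--Cartan element of $\h$ is a curved dg algebra structure on $\cJ$ over $\Omega$. It consists of an associative product $\star$, a derivation $D$ extending the differential of $\Omega$, and a two-form $F$ with $D^2=[F,-]_\star$ and $DF=0$. We must find such a structure for which $\star-\mu$, $D-d-\omega$ and $F$ have valuation at least $\frac13-O(\eta)$. In this proof, $\approx$ means that two elements, or two operators, differ by a term of such valuation.

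Let $*$ and $\nabla$ be the product and the differential of $\cM_I$, and let $q_0$ be the matrix with $(\alpha,\beta)$-entry $t_\beta$. For the ordinary matrix product we have
\[
q_0^2=q_0,\qquad q_0aq_0=\tr(q_0aq_0)\,q_0,\qquad(dq_0)q_0=0,\qquad(dq_0)^2=0.
\]
In particular $q_0*q_0\approx q_0$. Iterating $a\mapsto3a*a-2a*a*a$ from $q_0$ therefore converges to an idempotent $q\approx q_0$. The corner $q*\cM_I*q$ is a curved dg algebra, with derivation $a\mapsto q*\nabla a*q$ and curvature $q*\nabla q*\nabla q$.

The sum of the diagonal entries, $\tr:q*\cM_I*q\longrightarrow\cJ_I$, is an isomorphism of $\Omega_I$-modules. Indeed, both of its composites with $f\mapsto q*(fq_0)*q$ are $\approx1$. We transport the curved structure along $\tr$. The displayed identities and \eqref{eqomega} give $\star\approx\mu$, $D\approx d+\omega$ and $F\approx0$.

It remains to check compatibility with faces. On the face $t_\gamma=0$, the column $\gamma$ vanishes in $q_0$, in $q$ and in every element of the corner. On matrices with this property, deleting the row and the column $\gamma$ is a morphism of dg algebras to $\cM_{I\setminus\{\gamma\}}$. It preserves $q_0$, hence $q$, and it preserves $\tr$.
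\end{proof}

\section{Dequantization}\label{pardequant}

\subsection{From $\h$ to $\g$}

Since $\Psi$ is $\GL_r$-equivariant, its $\Omega$-linear extension is independent of the chart and commutes with $d$. It is thus an $\mathsf L_\infty$-morphism $\g\longrightarrow\h$. The next proof is a quantitative form of the Goldman--Millson argument \cite{gm}.

\begin{prop}\label{propdequant}
There is $S\in\g^1$ with $R(S)=0$ and $v(S-\omega)\geq\frac14$.
\end{prop}

\begin{proof}
We only use elements of degree at most $4$, so all arities and form degrees are bounded by absolute constants.

\emph{Convergence.} Graph operations have integer coefficients and commute with rescaling $y$, so they have valuation at least $0$. By Proposition \ref{propformality}, $v(\Psi_n/n!)\geq-nO(\eta)$. For $S\in\g^1$ with $v(S-\omega)\geq\frac14$, put
\[
\Psi(S)=\sum_{n\geq1}\frac1{n!}\Psi_n(S,\dots,S),\qquad\Psi^S(\xi)=\sum_{n\geq0}\frac1{n!}\Psi_{n+1}(S,\dots,S,\xi).
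\]
Expand $S=\omega+(S-\omega)$. The one-form $\omega$ occurs a bounded number of times in any nonzero term, and each factor $S-\omega$ contributes $\frac14$. Hence both series converge. We have $\Psi(\omega)=\omega$ and $v(\Psi^\omega)\geq-O(\eta)$. Both $\Psi(S)-\omega$ and $\Psi^S-\Psi^\omega$ have valuation at least $\frac14-O(\eta)$. For $\xi\in\g^1$ with $v(\xi)\geq\frac14$,
\[
v\big(\Psi(S+\xi)-\Psi(S)-\Psi^S(\xi)\big)\geq2v(\xi)-O(\eta).
\]
The $\mathsf L_\infty$-relations give $R(\Psi(S))=\Psi^S(R(S))$.

\emph{The linear problem.} Write $d_\omega=d+[\omega,-]$, and define on $\g[1]\oplus\h$ the operator
\[
Q(\xi,\zeta)=\big({-d_\omega\xi},\ \Psi^\omega(\xi)+(d_\omega+\delta)\zeta\big).
\]
By the $\mathsf L_\infty$-relations, each term of $Q^2$ contains $R(\omega)$, so $v(Q^2)\geq\frac13-O(\eta)$. We have $Q=Q_0+Q_+$, where $Q_+$ raises the form degree and $Q_0$ is the differential of the cone of $\Psi_1:(\g,0)\longrightarrow(\h,\delta)$.

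The inclusion of the Koszul resolution of $\Z[y]$ in its bar resolution is a homotopy equivalence of graded bimodules. On each chart, it induces an $\Omega$-linear homotopy equivalence $(\h,\delta)\longrightarrow(\g,0)$ in which all maps have valuation at least $0$, and of which $\Psi_1$ is a section. We obtain contracting homotopies $h_\alpha$ for $Q_0$ on the charts, and a global one $h=\sum t_\alpha h_\alpha$ with $v(h)\geq-O(\eta)$.

Now $Qh+hQ=1+N$, where $N$ raises the form degree. So $1+N$ has an inverse of valuation at least $-O(\eta)$. Moreover $[Q,N]=[Q^2,h]$. Given an element $e$, put $e'=h(1+N)^{-1}e$. Then $e-Qe'=hQ(1+N)^{-1}e$, whence
\begin{equation}\label{eqlinear}
v(e')\geq v(e)-O(\eta),\qquad v(e-Qe')\geq\min\big(v(Qe),\,v(e)+\tfrac13\big)-O(\eta).
\end{equation}

\emph{The iteration.} Let $S\in\g^1$ and $T\in\h^1$ differ from $\omega$ by terms of valuation at least $\frac14$, with $R(T)=0$. Consider the error $e=(R(S),T-\Psi(S))$, and put $a=v(e)$. We start from $S=\omega$ and the element $T$ of Proposition \ref{propcurved}, for which $a\geq\frac13-O(\eta)$.

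The Bianchi identity for $S$, together with $R(T)=0$ and $R(\Psi(S))=\Psi^S(R(S))$, gives $v(Qe)\geq a+\frac14-O(\eta)$. Write $e'=(\xi,\zeta)\in\g^1\oplus\h^0$. Replace $S$ by $S+\xi$, and $T$ by its gauge transform
\[
\exp(\zeta)\cdot T=T-(d+\delta)\zeta-[T,\zeta]+\cdots,
\]
which converges because $v(\zeta)>\eta$. By the estimates above, the new error is $e-Qe'$ up to terms of valuation at least $a+\frac14-O(\eta)$. So by \eqref{eqlinear}, $a$ increases by at least $\frac15$. The elements $S$ and $T$ change by terms of valuation at least $a-O(\eta)\geq\frac14$. We can therefore iterate, and the $S$ converge to a solution.
\end{proof}

\subsection{The Poisson algebra $\cP$}

To solve differential equations in $y$ we need divided powers. We also need a further variable $\ell$, to kill the first cohomology of the fibres of the frame bundle. Let $\cP_I(V)$ be the completion of $\Omega_I(V)[y,\ell]$ for
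\[
v(y^\nu)=v(\nu!)+\tfrac13|\nu|,\qquad v(\ell^j)=v(j!),
\]
and define $\cP(V)$ by compatible families as before. On $U_\alpha$, let $\nabla^0_\alpha$ be the $A_\alpha$-linear derivation of $\cP$ that agrees with $d$ on $z$, $t$, $\theta$, kills $dx$, $dz$, $dt$, and satisfies
\[
\nabla^0_\alpha y_a=-dx_a,\qquad\nabla^0_\alpha\ell=-\tr\theta.
\]
It squares to zero.

\begin{mydef}\label{defpoisson}
A \emph{curved Poisson structure} on $\cP$ consists of
\begin{itemize}
\item an $\Omega$-bilinear Poisson bracket $\{-,-\}$ of degree $0$ and valuation at least $\frac14$;
\item a derivation $\nabla$ of degree $1$ of the product and the bracket, which extends $d$ on $\Omega$ and satisfies $v(\nabla-\nabla^0_\alpha)\geq\frac14$ on affine opens of $U_\alpha$;
\item an element $F\in\cP^2(X)$ with $\nabla^2=\{F,-\}$ and $\nabla F=0$.
\end{itemize}
\end{mydef}

\begin{cor}\label{corpoisson}
There is a curved Poisson structure on $\cP$ with $v(F)\geq\frac14$.
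\end{cor}

\begin{proof}
The divergence in $y$ is a $\GL_r$-equivariant derivation of the Schouten bracket. Therefore $\xi\mapsto\xi+\partial_\ell\wedge\operatorname{div}\xi$ is a morphism of dg Lie algebras from $\g$ to the polyvector fields in $y$ and $\ell$, and it does not lower valuations. Apply it to the element $S$ of Proposition \ref{propdequant}. The components of the image of arity $2$, $1$ and $0$ give the bracket, $\nabla-d$ and $\pm F$. The required identities are the components of the Maurer--Cartan equation. Finally, the derivation obtained in the same way from $\omega_\alpha$ differs from $\nabla^0_\alpha$ by the de Rham differential of $A_\alpha$, which has valuation at least $\frac13$.
\end{proof}

\subsection{Approximately horizontal sections}

For affine $V\subseteq U_\alpha$, let $\ev:\cP(V)\longrightarrow A_\alpha(V)[1/p]$ be the evaluation of the degree zero part at the vertex $\alpha$ and at $z=y=\ell=0$.

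\begin{lemma}\label{lempoincare}
There is an operator $H$ of degree $-1$ on $\cP(V)$ with $v(H)\geq0$, such that $\nabla^0_\alpha H+H\nabla^0_\alpha=1-\ev$ in degrees at most $2$.
\end{lemma}

\begin{proof}
As $V\subseteq U_\alpha$, a family is determined by its components with $\alpha\in I$. Eliminate $t_\alpha$. Then $(\cP_I,\nabla^0_\alpha)$ is the completed tensor product of $A_\alpha[1/p]$, of the de Rham complexes of the pairs
\[
(s,ds)=(t_\beta,dt_\beta),\quad(z_i,dz_i),\quad(y_a,-dx_a),
\]
and of the complex $C$ generated by $\theta$ and $\ell$. The homotopy $s^jds\mapsto s^{j+1}/(j+1)$ preserves valuations. We apply it to one pair after another, in a fixed order. This is compatible with the faces $t_\beta=0$, so it remains to treat $C$.

The elements of $C$ of nonnegative valuation form a complex of complete torsion-free $\Z_p$-modules. Its reduction is obtained from $C^*(\gl_r,\F_p)$ by adjoining a divided power variable $\ell$ with differential $-\tr\theta$. The group $H^1(\gl_r,\F_p)$ is spanned by the trace, and we claim that $H^2(\gl_r,\F_p)=0$. The diagonal matrices act semisimply on cochains and trivially on cohomology, so it suffices to consider a cocycle $\phi$ of weight zero. The cocycle identity on $(D,E_{ab},E_{ba})$, with $D$ diagonal, gives $\phi(D,E_{aa}-E_{bb})=0$. Thus $\phi$ vanishes on pairs of diagonal matrices. The identity on $(E_{ab},E_{bc},E_{ca})$ shows that $\phi(E_{ab},E_{ba})=\phi_a-\phi_b$ for some scalars $\phi_a$. Hence $\phi$ is a coboundary.

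Filtering by the degree in $\ell$, we find that the reduction of $C$ has cohomology $\F_p$, $0$, $0$ in degrees $0$, $1$, $2$. A splitting of it in these degrees lifts to $\Z_p$ by Nakayama's lemma, which gives the required homotopy.
\end{proof}

Fix a curved Poisson structure, and note that $v(\nabla)\geq0$ and $v(\nabla^2)\geq\frac14$. For real numbers $a<b$ with $b-a\leq v(\nabla^2)$, the quotient
\[
\cP[a,b)=\{f\in\cP:v(f)\geq a\}\,/\,\{f\in\cP:v(f)\geq b\}
\]
is a complex of presheaves under $\nabla$. Let $\cO[a,b)$ be its kernel in degree $0$. The next lemma converts real estimates into statements about integral powers of $p$.

\begin{lemma}\label{lemwindow}
For affine $V\subseteq U_\alpha$, the complex $\cP[a,b)(V)$ is exact in degrees $1$ and $2$, and
\[
\ev:\cO[a,b)(V)\longrightarrow p^{\lceil a\rceil}A_\alpha(V)/p^{\lceil b\rceil}A_\alpha(V)
\]
is bijective. In particular, for $0<b\leq v(\nabla^2)$, the algebra $\cO[0,b)$ is the structure sheaf of a smooth lift of $X$ over $W_{\lceil b\rceil}$.
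\end{lemma}

\begin{proof}
If $b-a\leq\frac14$, then $\nabla$ acts as $\nabla^0_\alpha$, and Lemma \ref{lempoincare} applies. The general case follows by subdividing $[a,b)$ and using long exact sequences. Thus $\cO[0,b)$ is a sheaf of commutative flat $W_{\lceil b\rceil}$-algebras on the basis of affine opens contained in a chart. Its reduction modulo $p$ is $\cO[0,\frac14)$. The ideal $(p,z)$ has valuation at least $\frac23$, so $\widehat\cO\longrightarrow\cP$ induces a ring homomorphism $\cO_X\longrightarrow\cO[0,\frac14)$. This map is independent of the chart and inverse to $\ev$.
\end{proof}

\section{Removing the twists}\label{paruntwist}

\subsection{The Hodge theory of a truncated lift}

The following is a case of the degeneration theorem of Fontaine--Messing and Kato \cite{fm,kato}, and for $n=1$ it is due to Deligne and Illusie \cite{di}. We give the argument because we only have a lift to $W_{n+1}$, and not to $W$.

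\begin{prop}\label{prophodge}
Let $X_{n+1}$ be a smooth lift of $X$ over $W_{n+1}$, with reduction $X_n$ over $W_n$. Then the map
\[
H^2_\cris(X/W_n)=H^2(X_n,\Omega^\bullet_{X_n})\longrightarrow H^2(X_n,\cO_{X_n})
\]
is surjective.
\end{prop}

\begin{proof}
Let $\Fil^i=\Omega^{\geq i}_{X_n}$. There is an exact sequence of complexes
\begin{equation}\label{eqfl}
0\longrightarrow\bigoplus_{i=1}^3\Fil^i\xrightarrow{\ \iota\ }\bigoplus_{i=0}^3\Fil^i\longrightarrow K\longrightarrow0,
\end{equation}
where $\iota$ sends $f\in\Fil^i$ to $(f,-pf)\in\Fil^{i-1}\oplus\Fil^i$. Here $K^j=\Omega^j_{X_n}$, and the differential on $K^j$ is $pd$ for $j\leq2$ and $d$ for $j\geq3$.

A $p$-power of an ample line bundle lifts to $X_{n+1}$. So $X_{n+1}$ embeds in a projective space $P$ over $W$, which has a Frobenius lift $\varphi$. Let $\mathcal D$ be the completed divided power envelope of $X$ in $P$, and let $\mathcal I_n\subseteq\mathcal D/p^n$ be the ideal of $X_n$. By the filtered Poincar\'e lemma \cite[Thm.~7.2]{bo}, the complex $\mathcal I_n^{[i-\bullet]}\otimes\Omega_P^\bullet$ maps quasi-isomorphically to $\Fil^i$.

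Locally, $X_{n+1}$ extends to a smooth formal subscheme of $P$, with ideal $\mathcal I\subseteq\mathcal D$. For $i\leq3$, the map $\varphi_i=\varphi/p^i$ is defined on $\mathcal I^{[i]}/p^n=\mathcal I_n^{[i]}$, and on generators it is
\[
\varphi_i\Big(\prod_jf_j^{[\nu_j]}\Big)=\frac{p^{|\nu|-i}}{\nu!}\prod_j\varphi_1(f_j)^{\nu_j}\qquad(f_j\in\mathcal I,\ |\nu|\geq i).
\]
The coefficient is integral, and $\varphi_1(f)$ modulo $p^n$ only depends on $f$ modulo $p^{n+1}$. Hence $\varphi_i$ is independent of the local extension and is defined globally. Using $\varphi/p$ on $\Omega^1_P$, we obtain chain maps
\[
\varphi_i:\mathcal I_n^{[i-\bullet]}\otimes\Omega_P^\bullet\longrightarrow(\mathcal D/p^n)\otimes\Omega_P^\bullet
\]
such that $\varphi_{i-1}$ restricts to $p\varphi_i$. They define a Frobenius-semilinear morphism $K\longrightarrow\Fil^0$ in the derived category.

By comparing two embeddings with their product, we can compute this morphism locally from a Frobenius lift on a formal lift of $X_{n+1}$ itself. In degrees $j\leq3$ it then agrees with $\varphi^*/p^j:(\Omega^\bullet_{X_n},pd)\longrightarrow(\Omega^\bullet_{X_n},d)$. The latter is a quasi-isomorphism, because modulo $p$ it induces the inverse Cartier isomorphism. So $H^2(X,K)$ and $H^2(X,\Fil^0)$ have the same finite length.

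Let $\iota^j$ be the map induced by $\iota$ on $H^j$. The sequence \eqref{eqfl} gives
\[
\len H^2(X,K)=\len H^2(X,\Fil^0)+\len\ker\iota^2+\len\ker\iota^3,
\]
so $\iota^3$ is injective. An element of the kernel of $H^3(X,\Fil^1)\longrightarrow H^3(X,\Fil^0)$ that is killed by $p$ lies in $\ker\iota^3$. This kernel is therefore zero, which is equivalent to the assertion.
\end{proof}

\subsection{The class of a two-form}

Fix a curved Poisson structure, and put $\eps=\frac1{20}$. Let $G$ be a $2$-cocycle of $\cP[a,b)(X)$. By Lemma \ref{lemwindow}, in $\cP[a,b)$ we can solve $G=\nabla\chi_\alpha$ on $U_\alpha$ and $\chi_\beta-\chi_\alpha=\nabla f_{\alpha\beta}$ on $U_{\alpha\beta}$. The \v Cech coboundary of $f$ defines a class
\[
[G]\in H^2(X,\cO[a,b)).
\]
It is additive in $G$, vanishes on coboundaries, and is natural for the maps that decrease $a$ and $b$. If $[a,b)$ contains exactly one integer $j$, division by $p^j$ identifies $\cO[a,b)$ with $\cO_X$. If it contains no integer, then $\cO[a,b)=0$.

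\begin{lemma}\label{lemclass}
\begin{enumerate}
\item If $[G]=0$, there is $\chi\in\cP^1(X)$ with $v(\chi)\geq a-2\eta$ and $v(G+\nabla\chi)\geq b-2\eta$.
\item Let $1\leq n\leq\infty$, and let $\kappa\in H^2(X,\cO_X)$ come from $H^2_\cris(X/W_n)$. There is $c\in\Omega^2(X)$ with $v(c)\geq-3\eta$ and $v(dc)\geq n-4\eta$, whose class in $\cP[-\eps,\eps)$ is $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may choose $f$ to be a \v Cech cocycle in $\cP[a,b)$. Lift the $\chi_\alpha$ and $f_{\alpha\beta}$ to $\cP$, and put $f_\alpha=\sum_\gamma t_\gamma f_{\gamma\alpha}$. The forms $\nabla f_\alpha-\chi_\alpha$ agree on overlaps up to terms of valuation at least $b-\eta$. Then $\chi=\sum t_\alpha(\nabla f_\alpha-\chi_\alpha)$ has the required properties.

For (2), crystalline cohomology is computed by the \v Cech--de Rham complex of the completed divided power envelope of $X$ in $Z$ \cite{bo}. Represent a preimage of $\kappa$ by an alternating cochain over $W$ that is a cocycle modulo $p^n$. The envelope maps to elements of $\Omega$ of nonnegative valuation, and its divided power ideal to elements of valuation at least $\frac23$. The Whitney map
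\[
(c_{\alpha_0\dots\alpha_j})\longmapsto\sum t_{\alpha_0}\,dt_{\alpha_1}\cdots dt_{\alpha_j}\,c_{\alpha_0\dots\alpha_j}
\]
is a chain map to $\Omega(X)$, and it costs $(j+1)\eta$ in valuation. This gives a form $c$ with the stated bounds.

Forms on $Z$ of positive degree have valuation at least $\frac13$, so only the term $j=2$ survives in $\cP[-\eps,\eps)$. Its coefficients are a cocycle $c_{\alpha\beta\gamma}$ representing $\kappa$. We can then take $\chi_\alpha=\sum c_{\alpha\beta\gamma}t_\beta\,dt_\gamma$ and $f_{\alpha\beta}=\pm\sum c_{\alpha\beta\gamma}t_\gamma$, which shows that $[c]=\pm\kappa$. We replace $c$ by $-c$ if necessary.
\end{proof}

\subsection{The commutative lift}

\subsubsection{Gauge transformations}

An element $\chi\in\cP^1(X)$ with $v(\chi)\geq0$ transforms a curved Poisson structure into one with the same bracket:
\[
\nabla^\chi=\nabla+\{\chi,-\},\qquad F^\chi=F+\nabla\chi+\tfrac12\{\chi,\chi\}.
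\]
Successive transformations add up, and they do not change the complexes $\cP[a,b)$ with $b-a\leq\frac14$. The algebra $\Omega$ is Poisson central, so our aim is to move $F$ into $\Omega^2(X)$. Closed two-forms play a similar role in the deformation theory of holomorphic Poisson manifolds \cite{hitchin,fima}.

\begin{mydef}
Let $1\leq a\leq m\leq\infty$ be integers or $\infty$, with $a$ finite. A \emph{triple of level $(a,m)$} consists of a curved Poisson structure $(\nabla,F)$ and a form $c\in\Omega^2(X)$ such that
\[
v(F-c)\geq a-\eps,\qquad v(dc)\geq m-4\eta.
\]
Note that $\nabla(F-c)=-dc$. If $a<m$, then $F-c$ is a cocycle in $\cP[a-\eps,a+\eps)$, and its class $\kappa\in H^2(X,\cO_X)$ is the \emph{obstruction} of the triple.
\end{mydef}

\begin{lemma}\label{lemstep}
\begin{enumerate}
\item There is a triple of level $(1,\infty)$.
\item Let $(\nabla,F,c)$ have level $(a,m)$ with $a<m$, and suppose that its obstruction comes from $H^2_\cris(X/W_{m-a})$. Then there is a triple $(\nabla^\chi,F^\chi,c')$ of level $(a+1,m)$ with $v(\chi)\geq a-2\eps$ and $v(c'-c)\geq a-\eps$.
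\end{enumerate}
\end{lemma}

\begin{proof}
We first show that there is no obstruction between consecutive integers. Let $j\geq0$ be an integer, and suppose that $v(dc)\geq j+1-4\eta$ and $v(F-c)\geq b$, where $j+\frac\eps2\leq b<j+1-\eps$. Then $F-c$ is a cocycle in $\cP[b,b+\frac\eps2)$, and this interval contains no integer. Lemma \ref{lemclass}(1) gives $\chi$ with $v(\chi)\geq b-2\eta$ and
\[
v(F^\chi-c)\geq b+\tfrac\eps2-2\eta,
\]
because $v(\{\chi,\chi\})\geq2b-4\eta+\frac14$. After finitely many such steps, $v(F-c)\geq j+1-\eps$.

For (1), apply this to the structure of Corollary \ref{corpoisson}, with $c=0$ and $j=0$.

For (2), obtain $c'$ by adding to $c$ the form of Lemma \ref{lemclass}(2), multiplied by $p^a$. Then $v(dc')\geq m-4\eta$, and $F-c'$ has class zero in $\cP[a-\eps,a+\eps)$. By Lemma \ref{lemclass}(1), a gauge transformation of valuation at least $a-\eps-2\eta$ achieves $v(F-c')\geq a+\eps-2\eta$. Now apply the first paragraph with $j=a$.
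\end{proof}

\subsubsection{The bootstrap}

\begin{prop}\label{propbootstrap}
The obstruction of every triple of level $(a,m)$ with $a<m$ comes from $H^2_\cris(X/W_{m-a})$.
\end{prop}

\begin{proof}
Suppose first that $m$ is finite. We use induction on $n=m-a$. Let $(\nabla,F,c)$ be the triple and $\kappa$ its obstruction.

The triple also has level $(a,m-1)$. The induction hypothesis applies to all levels $(a',m-1)$ with $a\leq a'<m-1$. So $n-1$ applications of Lemma \ref{lemstep}(2) give a triple $(\nabla^\chi,F^\chi,c')$ of level $(m-1,m-1)$, with $v(\chi)\geq a-2\eps$ and $v(c'-c)\geq a-\eps$. For $n=1$ we take $\chi=0$ and $c'=c$. Since $c'$ is central,
\[
v\big((\nabla^\chi)^2\big)=v\big(\{F^\chi-c',-\}\big)\geq m-1-\eps+\tfrac14=:b.
\]
From now on we form the complexes $\cP[-,-)$ with $\nabla^\chi$. As $\lceil b\rceil=m$, Lemma \ref{lemwindow} provides a smooth lift $X_m$ of $X$ over $W_m$, with structure sheaf $\cO[0,b)$. Let $X_n$ be its reduction over $W_n$.

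Consider $G=F^\chi-c$, with the original form $c$. It satisfies $v(G)\geq a-\eps$ and $v(\nabla^\chi G)=v(dc)\geq m-4\eta$. It is therefore a cocycle in $\cP[a-\eps,m-1+\eps)$, an interval of length less than $b$. By Lemma \ref{lemwindow}, multiplication by $p^a$ identifies $\cO_{X_n}$ with $\cO[a-\eps,m-1+\eps)$. Hence $G$ has a class in $H^2(X_n,\cO_{X_n})$.

The reduction of this class modulo $p$ is $\kappa$. Indeed, $G-(F-c)=\nabla\chi+\frac12\{\chi,\chi\}$ is a coboundary in $\cP[a-2\eps,a+\eps)$, where $\nabla$ and $\nabla^\chi$ agree. Finally, $a\geq1$ gives $m\geq n+1$, so $X_n$ lifts to $W_{n+1}$. By Proposition \ref{prophodge}, the class of $G$ comes from $H^2_\cris(X/W_n)$, and hence so does $\kappa$.

If $m=\infty$, the finite case shows that $\kappa$ comes from $H^2_\cris(X/W_n)$ for every $n$. These modules have finite length, so by the Mittag-Leffler condition $\kappa$ comes from their limit $H^2_\cris(X/W)$.
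\end{proof}

\begin{theorem}\label{thmprestack}
If $p\geq p_0$ and $X$ has a prestack lift, then $X$ lifts to a smooth formal scheme over $W$.
\end{theorem}

\begin{proof}
By Lemma \ref{lemstep} and Proposition \ref{propbootstrap}, we can construct successively triples of level $(a,\infty)$ for $a=1,2,\dots$. The gauge transformations and the changes in $c$ tend to zero. In the limit we obtain a curved Poisson structure with $F\in\Omega^2(X)$, and hence with $\nabla^2=0$. By Lemma \ref{lemwindow}, the sheaves $\cO[0,n)$ define a compatible system of smooth lifts of $X$ over the rings $W_n$.
\end{proof}

\section{Liftability and derived categories}\label{parderived}

\subsection{The prestack of a lifted category}

The following construction is a derived version of Lowen's passage from abelian deformations to prestacks \cite{lowen}.

\begin{prop}\label{propcategory}
Let $B$ be a $p$-adically complete torsion-free dg $W$-algebra, and let $\Phi:D_\qc(X)\longrightarrow D(B/p)$ be a $k$-linear fully faithful exact functor. Then $X$ has a prestack lift.
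\end{prop}

\begin{proof}
For each affine open $j:V\hookrightarrow X$, represent $\Phi(j_*\cO_V)$ by a semifree module $P_V$. For $V'\subseteq V$, adjunction shows that the complex $\Hom(P_V,P_{V'})$ has cohomology $\cO_X(V')$, concentrated in degree $0$.

Let $\widetilde P_V$ be the completed free graded $B$-module on a basis of $P_V$. Lift the differential to an operator $\partial$ satisfying the Leibniz rule. If $\partial^2=p^nC$, then $C$ reduces to a $2$-cocycle of $\Hom(P_V,P_V)$. This is a coboundary, so a correction of $\partial$ divisible by $p^n$ makes $\partial^2$ divisible by $p^{n+1}$. In the limit, $\partial^2=0$.

The complexes $\Hom(\widetilde P_V,\widetilde P_{V'})$ are complete and torsion-free, and they reduce to $\Hom(P_V,P_{V'})$. So for $V'\subseteq V$, their zeroth cohomology $\A(V,V')$ is complete and torsion-free, with reduction $\cO_X(V')$. Put $\A(V)=\A(V,V)$, and choose $g_{VV'}\in\A(V,V')$ lifting $1$, with $g_{VV}=1$. By Nakayama's lemma, $g_{VV'}$ is a basis of $\A(V,V')$ as a left $\A(V')$-module. The equations
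\[
g_{VV'}\,a=f_{VV'}(a)\,g_{VV'},\qquad c_{VV'V''}\,g_{V'V''}\,g_{VV'}=g_{VV''}
\]
therefore define restrictions and twists. The identities of Definition \ref{defprestack} follow from the associativity of composition.
\end{proof}

\subsection{Derived invariance}

Let $Y$ be a smooth projective variety over $k$ with a formal lift $\mathfrak Y$. Choose a finite affine cover of $Y$, with intersections $V_I$. The diagram algebra $B=\bigoplus_{I\subseteq J}\cO_{\mathfrak Y}(V_J)$ of Gerstenhaber and Schack \cite{gs} is complete and torsion-free. Modules over $B/p$ are diagrams of $\cO_Y(V_I)$-modules, and restriction to the cover defines a functor
\begin{equation}\label{eqdiagram}
D_\qc(Y)\longrightarrow D(B/p).
\end{equation}
It is fully faithful. Indeed, between diagrams coming from $Y$, the derived $\Hom$ is the homotopy limit of the derived $\Hom$ complexes on the $V_I$. By Zariski descent, this is the derived $\Hom$ on $Y$.

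\begin{theorem}\label{thmmain}
Let $X$ be a smooth projective variety over a perfect field $k$ of characteristic $p\geq p_0$. The following are equivalent.
\begin{enumerate}
\item $X$ lifts to a smooth formal scheme over $W$.
\item $X$ has a prestack lift.
\item There are a $p$-adically complete torsion-free dg $W$-algebra $B$ and a $k$-linear fully faithful exact functor $D_\qc(X)\longrightarrow D(B/p)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The functor \eqref{eqdiagram} shows that (1) implies (3). By Proposition \ref{propcategory}, (3) implies (2). By Theorem \ref{thmprestack}, (2) implies (1).
\end{proof}

\begin{cor}\label{corderived}
Let $X$ and $Y$ be smooth projective varieties over a perfect field $k$ of characteristic $p\geq p_0$, and let $D^b(X)\longrightarrow D^b(Y)$ be a $k$-linear fully faithful exact functor. If $Y$ lifts to a smooth formal scheme over $W$, then so does $X$.
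\end{cor}

\begin{proof}
By Orlov's theorem \cite{orlov}, the functor is a Fourier--Mukai transform. Its kernel defines a functor $D_\qc(X)\longrightarrow D_\qc(Y)$ that preserves sums and compact objects and is fully faithful on compact objects. This functor is therefore fully faithful. Compose it with \eqref{eqdiagram} and apply Theorem \ref{thmmain}.
\end{proof}

\begin{opm}
The lift of $X$ that we construct is formal. If $H^2(X,\cO_X)=0$, or if the canonical bundle or its inverse is ample, then an ample line bundle lifts, and $X$ lifts to a smooth projective $W$-scheme by Grothendieck's existence theorem. We do not claim that the functor itself lifts to the two commutative lifts. Our argument also does not cover lifts over ramified extensions of $W$.
\end{opm}

\end{document}
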